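\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\A{\mathcal{A}}
\def\G{\mathcal{G}}
\def\HH{\mathcal{H}}
\def\LL{\mathcal{L}}
\def\X{\mathcal{X}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\eps{\varepsilon}
\newcommand\norm[1]{\left\lVert#1\right\rVert}
\newcommand\ip[2]{\langle #1,#2\rangle}

\begin{document}
\title{A central limit theorem for anomalous random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

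\begin{abstract}
Consider a graph with sub-Gaussian heat kernel estimates of walk dimension $\gamma$, in which every ball of radius $r$ has a copy within distance $O(r)$ of a base point. We prove a central limit theorem for symmetric, locally defined random walks whose jumps are dominated by a law with finite $\gamma$-moment. Each such walk has a covariance matrix of bounded size, and two walks satisfy a mutual local limit theorem if and only if their covariances agree. Neither self-similarity nor finite ramification is assumed. On the Sierpi\'nski gasket, and for walks with cubic symmetry on generalized Sierpi\'nski carpets, the limit is Brownian motion. For heavy tailed jumps on these graphs, Feller's condition with exponent $\gamma$ is necessary and sufficient for a Brownian limit.
\end{abstract}
\maketitle

\section{Introduction}

The central limit theorem says two things about a symmetric random walk on $\Z^d$ with finite second moment. The scaling limit is a diffusion, and it remembers only finitely many numbers about the step distribution. In this work we prove both statements on a large class of graphs with anomalous diffusion.

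Our starting point is the work of Murugan and Saloff-Coste \cite{MS1} on graphs with sub-Gaussian estimates. They found that the return probability of a heavy tailed walk changes its behavior when the jump index crosses the walk dimension $\gamma$. They suggested that on spaces with a scaling structure there should be a central limit theorem under a moment of order $\gamma+\eps$. Two-sided estimates for such walks and for related jump processes are now well understood \cite{MS2,CKW,GHH,BKKL}, but they hold only up to constants.

Limit theorems on fractals have been proved one family at a time. On finitely ramified fractals, renormalization acts on a finite-dimensional space of networks; see Kozlov \cite{Koz}, Kumagai and Kusuoka \cite{KK} and Sabot \cite{Sab}. On Sierpi\'nski carpets, Cao and Chen \cite{CC1,CC2} prove convergence and homogenization of diffusions by using the uniqueness theorem of Barlow, Bass, Kumagai and Teplyaev \cite{BBKT}. Cao, Chen and Qiu \cite{CCQ} treat anisotropic diffusions on the planar carpet. Uniqueness fails in general, already on the Vicsek set \cite{Met}. So a general theorem needs a substitute for the covariance matrix. We show that one exists as soon as the patterns of the graph repeat.

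Let $(\Gamma,\mu)$ be an infinite connected graph with symmetric edge weights $\mu_{xy}$; loops are allowed. Write $\mu(x)=\sum_y\mu_{xy}$, $d$ for the graph distance and $B(x,r)$ for closed balls. The natural random walk has transition probabilities $P(x,y)=\mu_{xy}/\mu(x)$ and heat kernel $p_n(x,y)=P^n(x,y)/\mu(y)$. Throughout, we assume that for some non-decreasing $V:[0,\infty)\to(0,\infty)$,
\begin{equation}\label{e-vol}
\inf_{x\sim y}\mu_{xy}>0,\quad \sup_x\mu(x)<\infty,\quad \mu(B(x,r))\asymp V(r),\quad V(2r)\le CV(r).
\end{equation}
We also assume the \emph{sub-Gaussian estimates} with some $\gamma\ge2$:
\begin{equation}\label{e-sg}
\begin{aligned}
p_n(x,y)&\le \frac{C}{V(n^{1/\gamma})}\exp\Big[-c\Big(\frac{d(x,y)^\gamma}{n}\Big)^{\frac1{\gamma-1}}\Big],&& n\ge1,\\
(p_n+p_{n+1})(x,y)&\ge \frac{c}{V(n^{1/\gamma})}\exp\Big[-C\Big(\frac{d(x,y)^\gamma}{n}\Big)^{\frac1{\gamma-1}}\Big],&& n\ge1\vee d(x,y).
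\end{aligned}
\end{equation}

Let $K(x,y)=k(x,y)\mu(y)$ be a Markov operator with symmetric kernel $k$, and put $L_K=I-K$. Let $X^K$ be the continuous time walk with semigroup $H_t^K=e^{-tL_K}$, and let $h^K_t$ be its kernel with respect to $\mu$. The tail of $K$ is
\[
T(r)=T_K(r):=\sup_x\sum_{y:\,d(x,y)>r}K(x,y).
\]
Our moment condition is
\begin{equation}\label{e-M}
\int_0^\infty r^{\gamma-1}T(r)\,dr<\infty\quad\text{and}\quad \inf_{d(x,y)=1}k(x,y)>0.\tag{$M_\gamma$}
\end{equation}
The integral is finite whenever the jumps have a uniformly bounded moment of order $\gamma+\eps$. We also consider kernels of the type studied in \cite{MS1}, namely
\begin{equation}\label{e-J}
k(x,y)\asymp\frac1{V(d(x,y))\,\phi(d(x,y))},\qquad x\ne y.\tag{$J_\phi$}
\end{equation}
Here $\phi:[0,\infty)\to[1,\infty)$ is non-decreasing and $\phi(2r)\le C\phi(r)$. \emph{Feller's condition} is
\begin{equation}\label{e-F}
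\frac{r^\gamma}{\phi(r)}=o(M_\phi(r))\ \text{ as }r\to\infty,\quad\text{where } M_\phi(r):=1+\int_0^r\frac{s^{\gamma-1}}{\phi(s)}\,ds.
\end{equation}
If $\phi$ is regularly varying of index $\beta$, then \eqref{e-F} means $\beta\ge\gamma$. We call $K$ \emph{admissible} if it satisfies \eqref{e-M}, or else \eqref{e-J} and \eqref{e-F}. We put $M\equiv1$ in the first case and $M=M_\phi$ in the second. The time scale of $K$ is
\[
\eta(r)=\eta_K(r):=r^\gamma/M(r).
\]

Next we need a substitute for identically distributed steps. An \emph{isomorphism} $g:B(x,R)\to B(x',R)$ is a bijection with $gx=x'$ that preserves $\mu(y)$ and $\mu_{yz}$ for all $y,z\in B(x,R)$. It maps $B(x,R/2)$ isometrically onto $B(x',R/2)$. Fix a vertex $o$ and a family $\G$ of isomorphisms. One may take all of them or, for a subgraph of a lattice, only the translations.

\begin{definition}
The graph is \emph{repetitive} if there is $C_0$ such that
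\begin{equation}\label{e-R}
\begin{gathered}
\text{for all $x\in\Gamma$ and $R\ge1$, some $g\in\G$ with domain $B(x,R)$}\\
\text{satisfies $d(o,gx)\le C_0R$.}
\end{gathered}\tag{$R$}
\end{equation}
The operator $K$ is \emph{local} if there is $\ell\ge1$ such that every $g\in\G$, with domain $B(x,R)$, satisfies $k(gy,gz)=k(y,z)$ for all $y,z\in B(x,R/2)$ with $0<d(y,z)\le R/\ell$.
\end{definition}

Condition \eqref{e-R} is a weak form of the linear repetitivity of Lagarias and Pleasants \cite{LP}. It holds for transitive graphs, linearly repetitive tilings, and the gasket, carpet and Vicsek graphs. Local operators can have unbounded range: any $K$ with $k(x,y)$ a function of $d(x,y)$ off the diagonal is local, and so is $P$.

Let $o_n\in\Gamma$ and $r_n\to\infty$. By \eqref{e-vol}, along a subsequence the spaces $(\Gamma,d/r_n,\mu/V(r_n),o_n)$ converge in the pointed measured Gromov--Hausdorff sense to a proper geodesic space $(\X,d,m,o)$. We realize this convergence inside one proper metric space $Z$. We say that $K$ \emph{converges} to a diffusion on $\X$ with transition density $\mathbf p_t$ if, whenever $x_n\to x$, $y_n\to y$ and $s_n\to t>0$,
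\[
V(r_n)\,h^K_{s_n\eta(r_n)}(x_n,y_n)\to\mathbf p_t(x,y),
\]
and $(X^K_{t\eta(r_n)})_{t\ge0}$ started at $x_n$ converges in law in $D([0,\infty),Z)$ to the diffusion started at $x$. Along a further subsequence $P$ converges (Proposition \ref{p-lim}). We denote the Dirichlet form of its limit by $(\E,\F)$ and call $(\X,\E)$ a \emph{scaling limit} of $\Gamma$.

Let $\nu_{f,g}$ be the energy measures of $\E$, normalized by $\nu_{f,g}(\X)=\E(f,g)$, and let $\nu_f=\nu_{f,f}$. The space $\HH$ of one-forms \cite{CS} is the real Hilbert space generated by symbols $\varphi\,\partial f$, with $\varphi$ bounded Borel and $f\in\F$, under the inner product
\[
\ip{\varphi\,\partial f}{\psi\,\partial g}=\int\varphi\psi\,d\nu_{f,g}.
\]
A \emph{tensor} is a bounded operator $A$ on $\HH$ that commutes with multiplication by bounded Borel functions. We write $\E_A(f)=\ip{A\partial f}{\partial f}$.

\begin{theorem}\label{t-main}
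Assume \eqref{e-vol}, \eqref{e-sg} and \eqref{e-R}. There is an integer $D$ with the following property. Every sequence $r_n\to\infty$ has a subsequence that defines a scaling limit $(\X,\E)$ with $o_n=o$, and an algebra $\A$ of tensors, such that:
\begin{enumerate}[(a)]
\item $\A$ is $*$-isomorphic to a unital $*$-algebra of real matrices of size at most $D$.
\item For every local $K$ satisfying \eqref{e-M}, there is a unique positive definite $\Sigma(K)\in\A$ such that $K$ converges to the diffusion with Dirichlet form $(\E_{\Sigma(K)},\F)$.
\item For every other admissible local $K$, each subsequence has a further subsequence along which $K$ converges to the diffusion with Dirichlet form $(\E_\Sigma,\F)$, for some positive definite $\Sigma\in\A$.
\end{enumerate}
\end{theorem}

We call $\Sigma(K)$ the \emph{covariance} of $K$. It is read off near one point and along one sequence of scales. Nevertheless it determines the walk from every starting point and at all large times.

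\begin{theorem}\label{t-llt}
In the setting of Theorem \ref{t-main}, let $K$ and $K'$ be local and satisfy \eqref{e-M}. The following are equivalent.
\begin{enumerate}[(a)]
\item $\Sigma(K)=\Sigma(K')$.
\item $\liminf_{t\to\infty}\sup_x\big\|h^K_t(x,\cdot)-h^{K'}_t(x,\cdot)\big\|_1=0$.
\item The limits of $K$ and $K'$ agree on every scaling limit along which both converge, whatever the base points and scales.
\item $\lim_{t\to\infty}V(t^{1/\gamma})\sup_{x,y}|h^K_t(x,y)-h^{K'}_t(x,y)|=0$.
\end{enumerate}
\end{theorem}

On the standard fractals the limit can be identified, and subsequences are not needed. The graphs in the next theorem are recalled in Section \ref{s-ex}. The length scale factor is $b$. The family $\G$ consists of translations for the gasket and of lattice isometries for carpets.

\begin{theorem}\label{t-carpet}
Let $\Gamma$ be the graph of the Sierpi\'nski gasket, or of a generalized Sierpi\'nski carpet in any dimension. Let $K$ be local.
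\begin{enumerate}[(a)]
\item If $K$ is admissible, there are $t_n\asymp\eta(b^n)$ such that $(b^{-n}X^K_{tt_n})_{t\ge0}$ converges in law to Brownian motion on the unbounded fractal, from every convergent sequence of starting points. The rescaled densities converge locally uniformly.
\item If $K$ satisfies \eqref{e-M}, there is $\sigma\in(0,\infty)$ such that
\[
\lim_{t\to\infty}V(t^{1/\gamma})\sup_{x,y}|h^K_t(x,y)-h^P_{\sigma t}(x,y)|=0.
\]
\item If $K$ satisfies \eqref{e-J}, then $(b^{-n}X^K_{tt_n})_{t\ge0}$ converges in law to Brownian motion as in (a), for some choice of $t_n$, if and only if \eqref{e-F} holds.
\end{enumerate}
\end{theorem}

\begin{example}\leavevmode
\begin{itemize}
\item On $\Z^d$ with translations, $\HH=L^2(\R^d;\R^d)$ and $\A$ consists of the constant matrices. Here $\Sigma(K)$ is $d$ times the usual covariance.
\item Let $\kappa$ be a probability on $\Z^d$ that has the symmetries of the cube and charges the unit vectors. On a carpet graph, take steps of law $\kappa$ and suppress those that land outside $\Gamma$. If $\sum_z|z|^\gamma\kappa(z)<\infty$, the limit is Brownian motion. On the gasket the only symmetry needed is $\kappa(z)=\kappa(-z)$.
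\item On the same graphs, let $k(x,y)=c|x-y|^{-d_f-\beta}$ for $x\ne y$, where $d_f$ is the Hausdorff dimension. There is a Brownian limit exactly when $\beta\ge\gamma$. At the threshold $\beta=\gamma$ of \cite{MS1}, the time scale is $t_n\asymp b^{n\gamma}/n$.
\item On the Vicsek tree with translations, the covariance is a diagonal $2\times2$ matrix; see Section \ref{s-ex}.
\end{itemize}
\end{example}

\begin{remark}\leavevmode
\begin{enumerate}[(a)]
\item Subsequences are unavoidable in Theorem \ref{t-main}, since $\Gamma$ may have many scaling limits. The map $\Sigma$ depends on the subsequence. By Theorem \ref{t-llt} its level sets do not. We do not claim that every positive definite element of $\A$ is the covariance of a walk.
\item Theorems \ref{t-main} and \ref{t-llt} use no uniqueness theorem. For carpets, Theorem \ref{t-carpet} uses \cite{BBKT} to identify the limit, as \cite{CC1,CC2} do. This is the reason for assuming cubic symmetry there.
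\item The bound on $\dim\A$ is inspired by the dimension counts for harmonic functions of Colding and Minicozzi \cite{CM} and Kleiner \cite{Kle}. The norm of a tensor is detected by harmonic functions on small balls. By \eqref{e-R}, all balls of a given radius can be moved into one ball of comparable radius, and there the harmonic functions form a compact family.
\end{enumerate}
\end{remark}

The function $\psi_K(n)=\sup_xk_{2n}(x,x)$, where $k_n$ is the kernel of $K^n$, was determined up to constants in \cite{MS1}. The covariance determines it up to a factor $1+o(1)$.

\begin{corollary}
In Theorem \ref{t-llt}, suppose that $\Sigma(K)=\Sigma(K')$, $\inf_xK(x,x)>0$ and $\inf_xK'(x,x)>0$. Then $V(n^{1/\gamma})\sup_{x,y}|k_n(x,y)-k'_n(x,y)|\to0$ and $\psi_K(n)/\psi_{K'}(n)\to1$.
\end{corollary}
\begin{proof}
The spectrum of $K$ stays away from $-1$. On it, $|\lambda^n-e^{-n(1-\lambda)}|\le Cn^{-1}e^{-cn(1-\lambda)}$. The spectral theorem and Proposition \ref{p-reg}(a) give $|k_n-h^K_n|\le C/(nV(n^{1/\gamma}))$, and likewise for $K'$. Proposition \ref{p-reg}(b) and the Cauchy--Schwarz inequality give $h^K_{2n}(x,x)\ge c/V(n^{1/\gamma})$ for large $n$. Now apply Theorem \ref{t-llt}(d).
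\end{proof}

\subsection{Preliminaries on Dirichlet forms and scale functions}
Constants implied by $\lesssim$ and $\asymp$ may depend on the graph and the operators, but not on points, radii or functions. Write $\nabla_{xy}f=f(y)-f(x)$. For a $\mu$-symmetric Markov operator $S$, put $S_{xy}=\mu(x)S(x,y)$ and
\[
\E_S(f;U)=\frac12\sum_{x,y\in U}S_{xy}(\nabla_{xy}f)^2,\qquad \E_S(f)=\E_S(f;\Gamma).
\]
The spectral theorem gives $\E_{S^n}\le n\E_S$. The functions $Y_s(x)=x/(1+sx)$ are operator monotone on $[0,\infty)$, and
\begin{equation}\label{e-Y}
Y_s\circ Y_t=Y_{s+t},\qquad Y_s(x)\le s^{-1}(1-e^{-sx})\le x.
\end{equation}
By \eqref{e-vol}, and by packing balls along a geodesic, there is $\alpha\ge1$ with
\begin{equation}\label{e-V}
R/r\lesssim V(R)/V(r)\lesssim(R/r)^\alpha,\qquad1\le r\le R.
\end{equation}
In particular, summing over annuli shows that \eqref{e-J} implies
\begin{equation}\label{e-tail}
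\sum_{y:\,d(x,y)>r}K(x,y)\asymp\sum_{j\ge0}\frac1{\phi(2^jr)},\qquad x\in\Gamma,\ r\ge1.
\end{equation}

\begin{lemma}\label{l-eta}
If $K$ is admissible, then $\eta$ is regularly varying of index $\gamma$, and
\[
R/r\lesssim\eta(R)/\eta(r)\le(R/r)^\gamma,\qquad0<r\le R.
\]
The product $\eta(r)T(r)$ is bounded on $(0,\infty)$ and tends to $0$ at infinity.
\end{lemma}
\begin{proof}
Under \eqref{e-M} this follows from the monotonicity of $T$. Under \eqref{e-F}, we have $M(2r)-M(r)\lesssim r^\gamma/\phi(r)=o(M(r))$. So $M$ is slowly varying and $1\le M(R)/M(r)\lesssim R/r$. Since $\gamma\ge2$, the bounds on $\eta$ follow. Finally, \eqref{e-tail} and \eqref{e-F} give $T(r)=o\big(\sum_j1/\eta(2^jr)\big)=o(1/\eta(r))$.
\end{proof}

\section{Poincar\'e and cutoff inequalities using discrete subordination}

Condition \eqref{e-M} gives no useful pointwise bound on $k$. We therefore prove the estimates we need directly, starting from the two inequalities below. The second is a cutoff inequality in the spirit of \cite{BB2,AB}. Write $U^\rho=\{x:d(x,U)\le\rho\}$, and $f_B$ for the mean of $f$ on $B$.

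\begin{proposition}\label{p-fi}
Let $K$ be admissible. There are constants $C,\Lambda$ such that the following hold.
\begin{enumerate}[(a)]
\item For every ball $B=B(x,r)$ with $r\ge1$ and every $f$,
\[
\sum_{y\in B}(f(y)-f_B)^2\mu(y)\le C\eta(r)\,\E_K(f;B(x,\Lambda r)).
\]
\item For every finite $U\subset\Gamma$, $\rho>0$ and integer $N\ge1$, there is $\chi:\Gamma\to[0,1]$, equal to $1$ on $U$ and to $0$ off $U^{3N\rho}$, with $\E_K(\chi)\le C\mu(U^{3N\rho})/\eta(\rho)$ and
\[
\sum_{x,y}K_{xy}f(x)^2(\nabla_{xy}\chi)^2\le\frac CN\,\E_K(f)+\frac C{\eta(\rho)}\norm f_2^2,\qquad f\in\ell^2(\Gamma,\mu).
\]
\end{enumerate}
\end{proposition}

We use a dyadic form of the subordination in \cite[Section 2]{MS1}. Let $Q=(P+P^2)/2$. By \cite[Lemma 2.2]{MS1}, the kernel $q_n$ of $Q^n$ satisfies both bounds in \eqref{e-sg}, with $q_n$ alone on the left. For $j\ge0$ put $n_j=2\lfloor2^{j\gamma}\rfloor$ and $Q_j=Q^{n_j}$, so that $\E_{Q_j}\lesssim2^{j\gamma}\E_P$. Put $w_j=T(2^{j-1})$ under \eqref{e-M}, and $w_j=1/\phi(2^j)$ otherwise. In both cases
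\begin{equation}\label{e-w}
\sum_{y:\,2^{j-1}<d(x,y)\le2^j}K(x,y)\lesssim w_j,\qquad\sum_{2^j\le r}2^{j\gamma}w_j\asymp M(r)\quad(r\ge1).
\end{equation}

\begin{lemma}\label{l-sub}
We have $\sum_jw_j\E_{Q_j}\lesssim\E_K$. In the second case, moreover, $\sum_jw_j(Q_j)_{xy}\lesssim K_{xy}$ for $x\ne y$.
\end{lemma}
\begin{proof}
Under \eqref{e-M}, $\sum_jw_j\E_{Q_j}\lesssim\sum_j2^{j\gamma}w_j\E_P\lesssim\E_K$. In the second case let $r=d(x,y)\ge1$. Then
\[
\sum_jw_j(Q_j)_{xy}\lesssim\sum_j\frac{e^{-cr/2^j}}{\phi(2^j)V(2^j)}\lesssim\frac1{\phi(r)V(r)}.
\]
For $2^j\ge r$ we used the lower bound in \eqref{e-V}. For $2^j<r$ we used the doubling of $\phi$ and $V$.
\end{proof}

\begin{lemma}\label{l-avg}
Let $J_{xy}\ge0$ be symmetric, vanish for $d(x,y)>2^j$, and satisfy $\sum_yJ_{xy}\le w\mu(x)$. For all functions $a\ge0$ and $f$,
\begin{align*}
\sum_{x,y}J_{xy}\,(a(x)\wedge a(y))(\nabla_{xy}f)^2
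&\lesssim\frac w{V(2^j)}\sum_{d(x,z)\le2^{j+1}}a(x)(\nabla_{xz}f)^2\\
&\lesssim w\sum_{x,z}(Q_j)_{xz}\,a(x)(\nabla_{xz}f)^2.
\end{align*}
\end{lemma}
\begin{proof}
Average $(\nabla_{xy}f)^2\le2(\nabla_{xz}f)^2+2(\nabla_{yz}f)^2$ over $z\in B(x,2^j)\subset B(y,2^{j+1})$. Sum the first term over $y$ and the second over $x$. This gives the first line. The second follows from the lower bound on $q_{n_j}$.
\end{proof}

Applying Lemma \ref{l-avg} to the dyadic pieces of $K$ and using \eqref{e-w}, we get
\begin{equation}\label{e-up}
\E_K(f)\lesssim M(r)\E_P(f)+T(r)\norm f_2^2,\qquad r\ge1.
\end{equation}
With $M=M_\phi$, this holds under \eqref{e-J} even if \eqref{e-F} fails.

\begin{proof}[Proof of Proposition \ref{p-fi}]
(a) Let $B'=B(x,\Lambda r)$, $y,z\in B$ and $2r^\gamma\le n\le4r^\gamma$. By the strong Markov property, the $Q$-chain killed on leaving $B'$ has $n$-step kernel at least
\[
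q_n(y,z)-\sup_{i\le n,\ y'\notin B'}q_i(y',z).
\]
This is $\gtrsim1/V(r)$ if $\Lambda$ is large.

For $2^j\le r$, let $S$ be the Markov operator on $B'$ that agrees with $Q_j$ off the diagonal. Choose an integer $l$ with $ln_j\in[2r^\gamma,4r^\gamma]$. Then $S^l$ dominates the killed chain at time $ln_j$, so
\[
\sum_{y\in B}(f(y)-f_B)^2\mu(y)\lesssim\E_{S^l}(f)\le l\,\E_S(f)\lesssim(r/2^j)^\gamma\,\E_{Q_j}(f;B').
\]
Under \eqref{e-M}, take $j=0$, use $\E_{Q_0}(f;B')\lesssim\E_K(f;B(x,\Lambda r+4))$, and enlarge $\Lambda$. In the second case, multiply by $2^{j\gamma}w_j$, sum over $2^j\le r$, and use \eqref{e-w} and Lemma \ref{l-sub}.

(b) If $\rho<1$, then $\eta(\rho)\le1$ and $\chi=\mathbf 1_U$ works. Let $\rho\ge1$, and first let $N=1$. Put
\[
s=\eps\rho^\gamma,\qquad v=(I+sL_P)^{-1}\mathbf 1_{U^{\rho/2}},\qquad\chi=(3v-1)_+\wedge1.
\]
By \eqref{e-sg}, $\EE_x\,d(x,X^P_t)^\gamma\lesssim t$. So for a small fixed $\eps$ we have $v\ge2/3$ on $U$ and $v\le1/3$ off $U^\rho$. Thus $\chi=1$ on $U$ and $\chi=0$ off $U^\rho$. Since $\E_P(v)\le\mu(U^\rho)/s$, the bound on $\E_K(\chi)$ follows from \eqref{e-up}.

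We have $0\le v\le1$ and $|L_Pv|\le1/s$. Hence $|(I-Q_j)v|\lesssim(2^j/\rho)^\gamma$. Let $I_j=\sum(Q_j)_{xy}f(x)^2(\nabla_{xy}v)^2$. Expanding $\E_{Q_j}(v,f^2v)$ by the discrete product rule and using the Cauchy--Schwarz inequality, we obtain
\[
\tfrac12I_j\le\ip{(I-Q_j)v}{f^2v}+\big(2I_j\,\E_{Q_j}(f)\big)^{1/2}.
\]
Therefore $I_j\lesssim\E_{Q_j}(f)+(2^j/\rho)^\gamma\norm f_2^2$. Now use $f(x)^2\le2(f(x)^2\wedge f(y)^2)+2(\nabla_{xy}f)^2$ and $|\nabla\chi|\le1\wedge3|\nabla v|$. Lemma \ref{l-avg}, Lemma \ref{l-sub} and \eqref{e-w} give
\begin{equation}\label{e-short}
\sum_{d(x,y)\le\rho}K_{xy}f(x)^2(\nabla_{xy}\chi)^2\lesssim\E_K(f)+\sum_{2^j\le2\rho}w_jI_j\lesssim\E_K(f)+\frac{\norm f_2^2}{\eta(\rho)}.
\end{equation}

For general $N$, let $\chi_i$ be the function just constructed for $U^{3i\rho}$, and put $\chi=N^{-1}\sum_{i=0}^{N-1}\chi_i$. The energy bound follows by convexity. If $d(x,y)\le\rho$, then $\nabla_{xy}\chi_i\ne0$ for at most one $i$. So \eqref{e-short} holds for $\chi$ with an extra factor $1/N$ on the right. Pairs with $d(x,y)>\rho$ contribute at most $T(\rho)\norm f_2^2\lesssim\norm f_2^2/\eta(\rho)$.
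\end{proof}

Combining the first inequality of Lemma \ref{l-avg} with Proposition \ref{p-fi}(a) and a covering of bounded overlap, we obtain the following. If $J\ge0$ is symmetric, vanishes for $d(x,y)>\rho$ where $\rho\ge1$, and satisfies $\sum_yJ_{xy}\le w\mu(x)$, then
\begin{equation}\label{e-dom}
\sum_{x,y}J_{xy}(\nabla_{xy}f)^2\lesssim w\,\eta_K(\rho)\,\E_K(f).
\end{equation}

\section{Exit times and equicontinuity}

In this section $K$ is admissible and $L=L_K$. Let $\tau_B$ be the exit time of $X^K$ from $B$, and let $\pi_t(\rho)=\sup_x\PP_x(\tau_{B(x,\rho)}\le t)$.

\begin{proposition}\label{p-reg}\leavevmode
\begin{enumerate}[(a)]
\item If $r\ge1$ and $t\ge\eta(r)$, then $h^K_t(x,y)+t|\partial_th^K_t(x,y)|\lesssim1/V(r)$.
\item If $r\ge1$, $t\le\eta(r)$ and $\rho>0$, then $\pi_t(\rho)\le Ce^{-c\rho/r}+tT(r)$.
\item For each $\eps>0$ there are $\delta,r_0>0$ with the following property. If $r\ge r_0$, $|u|\le1$ and $|Lu|\le1/\eta(r)$ on $\Gamma$, then $|u(x)-u(y)|\le\eps$ whenever $d(x,y)\le\delta r$.
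\end{enumerate}
\end{proposition}

The proof uses De Giorgi's iteration, which was adapted to anomalous scaling in \cite{AB,GHL2,CKW,GHH}.

\begin{lemma}\label{l-dg}
There is $\delta_0>0$ with the following property. Let $r\ge1$, $u:\Gamma\to[0,1]$ and $A=\{u>0\}\cap B(x,2r)$. If $Lu\le1/\eta(r)$ on $A$ and $\mu(A)\le\delta_0V(r)$, then $u\le1/2$ on $B(x,r)$.
\end{lemma}
\begin{proof}
First, if $f$ is supported in a nonempty set $A'\subset B(x,2r)$, then
\begin{equation}\label{e-fk}
\norm f_2^2\lesssim\eta(r)\big(\mu(A')/V(r)\big)^{1/\alpha}\E_K(f).
\end{equation}
Indeed, let $\rho=Cr(\mu(A')/V(r))^{1/\alpha}$ with $C$ large. By \eqref{e-V}, $\rho\ge1$ and $f$ vanishes on at least half of every ball of radius $\rho$. Sum Proposition \ref{p-fi}(a) over a $\rho$-net and use Lemma \ref{l-eta}.

Let $N$ be an integer to be chosen. For $i\ge0$ put
\[
B_i=B(x,r+2^{-i}r),\qquad v_i=\big(u-\tfrac12+2^{-i-1}\big)_+,\qquad A_i=\{v_i>0\}\cap B_i.
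\]
Let $\chi_i$ be the cutoff of Proposition \ref{p-fi}(b) for $U=B_{i+1}$ and $\rho_i=2^{-i}r/(8N)$, and let $f_i=\chi_iv_i$. The $\rho_i$-neighborhood of the support of $\chi_i$ lies in $B_i$. We have the identity
\[
\E_K(f_i)=\ip{Lv_i}{\chi_i^2v_i}+\frac12\sum_{y,z}K_{yz}v_i(y)v_i(z)(\nabla_{yz}\chi_i)^2.
\]
Since $Lv_i\le Lu$ on $A_i$, the first term is at most $\mu(A_i)/\eta(r)$. For $i=0$, the second term is at most $\E_K(\chi_0)$. For $i\ge1$, pairs with $d(y,z)>\rho_i$ contribute at most $T(\rho_i)\mu(A_i)$. The other contributing pairs lie in $B_i$, where $v_i\le f_{i-1}$. We bound them by Proposition \ref{p-fi}(b) with $f=f_{i-1}$.

Put $a_i=\mu(A_i)/V(r)$ and $e_i=\eta(r)\E_K(f_i)/V(r)$. We obtain
\[
e_0\le C_N,\qquad e_i\le\frac CNe_{i-1}+C_N2^{\gamma i}a_{i-1},\qquad a_{i+1}\le C4^ia_i^{1/\alpha}e_i.
\]
The last inequality follows from \eqref{e-fk}, because $f_i\ge2^{-i-2}$ on $A_{i+1}$.

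Choose $q$ with $2^{\gamma+2}q^{1/\alpha}=1/2$, and then $N$ with $C/N\le2^{\gamma-1}q$. The numbers $y_i=(2^\gamma q)^{-i}e_i$ and $z_i=q^{-i}a_i$ satisfy
\[
y_0\le C_1,\qquad y_i\le\tfrac12y_{i-1}+C_1z_{i-1},\qquad z_{i+1}\le C_12^{-i}z_i^{1/\alpha}y_i.
\]
Fix $i_0$ with $3C_1^22^{-i_0}\le1$, and let $\delta_0=q^{i_0}$. Since $a_i\le\delta_0$, we have $z_i\le1$ for $i\le i_0$. By induction, $y_i\le3C_1$ and $z_i\le1$ for all $i$. Thus $a_i\to0$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-reg}]
(a) Proposition \ref{p-fi}(a) gives $\norm f_2^2\lesssim\eta(r)\E_K(f)+\norm f_1^2/V(r)$ for $r\ge1$. We follow Nash's argument. If $\norm f_1=1$, then $\Phi(t)=\|H^K_tf\|_2^2$ satisfies
\[
\Phi(t+s\eta(r))\le e^{-cs}\Phi(t)+C/V(r).
\]
Fix $s$ large and iterate over $r=1,2,4,\dots$. By \eqref{e-V} and Lemma \ref{l-eta}, this bounds $h^K_t$. The spectral theorem gives $t|\partial_th_t^K|\lesssim\sup h^K_{t/2}$.

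(b) Let $B=B(x,8r)$, $s=\theta\eta(r)$ and $u(y)=\EE_ye^{-\tau_B/s}$. Then $Lu\le0$ on $B$. Also $1-u=G\mathbf 1_B$, where $G=(I+sL^B)^{-1}$ and $L^B$ is $L$ with Dirichlet condition off $B$. Let $\chi$ be the cutoff for $U=B(x,2r)$, $\rho=2r$ and $N=1$. On $B(x,2r)$ we have $u\le\chi-G\chi$, and
\[
\norm{\chi-G\chi}_2^2\le s\,\E_K(\chi)\lesssim\theta V(r).
\]
For a small fixed $\theta$, Lemma \ref{l-dg} applies to $(2u-1)_+$ and gives $u(x)\le3/4$.

A jump longer than $r$ occurs by time $t$ with probability at most $tT(r)$. Without such a jump, leaving $B(x,\rho)$ requires $l=\lfloor\rho/(9r)\rfloor$ successive exits from balls of radius $8r$. By the strong Markov property, these take total time at most $t$ with probability at most $e^{t/s}(3/4)^l$.

(c) Put $\Lambda'=2\Lambda+3$. We claim that the following holds for a small fixed $a>0$. Let $\rho\ge1$ and $h:\Gamma\to[0,1]$. Suppose that $Lh\ge-a/\eta(\rho)$ on $B(x,\Lambda'\rho)$ and that $h\ge1/2$ on at least half of $B(x,2\rho)$. Then $h\ge a/2$ on $B(x,\rho)$.

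To see this, let $v=h+a$, and let $\chi$ be the cutoff for $U=B(x,2\Lambda\rho)$ with width $\rho$ and $N=1$. Then
\begin{align*}
\E_K(\log v;U)&\le\frac12\sum_{y,z}K_{yz}v(y)v(z)\big(\nabla_{yz}(\chi/v)\big)^2\\
&=\E_K(\chi)-\ip{Lv}{\chi^2/v}\lesssim V(\rho)/\eta(\rho).
\end{align*}
By Proposition \ref{p-fi}(a), $\mu(\{h<a\}\cap B(x,2\rho))\lesssim V(\rho)/\log^2(4a)$. For small $a$, Lemma \ref{l-dg} applies to $(1-h/a)_+$ and proves the claim.

Let $\omega(\rho)$ be the oscillation of $u$ on $B(x,\rho)$, and suppose that $\omega(2\Lambda'\rho)\ge\eps$. Rescale $u$ affinely so that its minimum and maximum on $B(x,2\Lambda'\rho)$ are $0$ and $1$. Truncate the result to $[0,1]$ and call it $h$. On $B(x,\Lambda'\rho)$,
\[
|Lh|\le\eps^{-1}\big(1/\eta(r)+2T(\rho)\big).
\]
By Lemma \ref{l-eta}, this is at most $a/\eta(\rho)$ for $\rho_1\le\rho\le\delta_1r$, where $\rho_1$ and $\delta_1$ depend on $\eps$. The claim applies to $h$ or to $1-h$, so $\omega(\rho)\le(1-a/2)\,\omega(2\Lambda'\rho)$. Starting from $\rho=\delta_1r$, a number of iterations depending only on $\eps$ proves (c).
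\end{proof}

\section{Scaling limits and local symmetries}

The main result of this section is the following compactness statement. The use of equicontinuity to obtain local limits is as in \cite{CH}.

\begin{proposition}\label{p-lim}
Suppose that $(\Gamma,d/r_n,\mu/V(r_n),o_n)$ converges to $\X$, and let $K$ be admissible. Along a subsequence, $P$ and $K$ converge to conservative $m$-symmetric Feller diffusions. Their Dirichlet forms $\E$ and $\E^K$ are regular and strongly local, and have the same domain $\F$. There is a unique self-adjoint tensor $A_K$ with $\E^K=\E_{A_K}$, and $cI\le A_K\le CI$.
\end{proposition}

\begin{lemma}\label{l-comp}
Let $L_n,L_n'$ be positive multiples of symmetric Markov generators on $\Gamma$. Suppose that $\ip{e^{-tL_n}f}f/V(r_n)\to\ip{e^{-t\LL}f}f_{L^2(m)}$ for all $t>0$ and $f\in C_c(Z)$, and likewise for $L'_n$ and $\LL'$. Let $\lambda>0$. If for every $s>0$
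\[
Y_s(L_n)\le\lambda L_n'+o(1)I,
\]
then $\LL\le\lambda\LL'$ in the sense of forms.
\end{lemma}
\begin{proof}
Applying $Y_s$ gives $Y_{2s}(L_n)\le Y_s(\lambda L'_n)+o(1)I$. Both sides are affine in resolvents, which are Laplace transforms of the semigroups. Hence $Y_{2s}(\LL)\le Y_s(\lambda\LL')$. Let $s\downarrow0$.
\end{proof}

The next lemma is a form of the domination principle of Le Jan and Mosco; see \cite{Mos}.

\begin{lemma}\label{l-tensor}
Let $(\E,\F)$ be regular and strongly local.
\begin{enumerate}[(a)]
\item If $A$ is a self-adjoint tensor and $|\E_A|\le\lambda\E$, then $\norm A\le\lambda$.
\item If $(\E',\F)$ is a strongly local Dirichlet form with $c\E\le\E'\le C\E$, then there is a tensor $A$ with $cI\le A\le CI$ and $\ip{A\varphi\,\partial f}{\psi\,\partial g}=\int\varphi\psi\,d\nu'_{f,g}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\varphi,f\in\F\cap C_c(\X)$, the chain rule gives
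\[
\E_A(\varphi\cos nf)+\E_A(\varphi\sin nf)=\E_A(\varphi)+n^2\ip{A\varphi\,\partial f}{\varphi\,\partial f}.
\]
Letting $n\to\infty$, we get $|\ip{A\xi}\xi|\le\lambda\norm\xi^2$ for $\xi=\varphi\,\partial f$. By approximation this holds for all bounded Borel $\varphi$ and all $f\in\F$. It then holds for finite sums $\sum_i\mathbf 1_{U_i}\partial f_i$ with disjoint $U_i$, and these are dense in $\HH$. This proves (a).

The same computation for $\E'$ gives $c\nu_f\le\nu'_f\le C\nu_f$. So the bilinear form in (b) is bounded and coercive on the same dense subspace, and it defines $A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-lim}]
By Proposition \ref{p-reg}(a) and (c), the functions $V(r_n)h^K_{t\eta(r_n)}(x,y)$ are bounded and asymptotically equicontinuous. This holds uniformly in $x,y$ and for $t$ in compact subsets of $(0,\infty)$. So along a subsequence they converge to a continuous symmetric $\mathbf p_t(x,y)$. Proposition \ref{p-reg}(b) with $r=2t^{1/\gamma}r_n$ and Lemma \ref{l-eta} give
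\begin{equation}\label{e-exit}
\limsup_{n\to\infty}\pi_{t\eta(r_n)}(\rho r_n)\le C\exp(-c\rho/t^{1/\gamma}),\qquad\rho,t>0.
\end{equation}
Hence no mass is lost, the Chapman--Kolmogorov equation passes to the limit, and $\mathbf p_t$ defines a conservative Feller semigroup $\mathbf P_t$. By \eqref{e-exit} and Aldous' criterion the rescaled walks are tight, so they converge in law. The limit is continuous because $\eta(r_n)T(\rho r_n)\to0$ for every $\rho>0$. The form of a symmetric Feller process is regular. It is strongly local because the process is continuous and conservative \cite{FOT}. All of this applies to $P$ as well.

Put $L_n=\eta(r_n)L_K$ and $L_n^0=r_n^\gamma L_P$. By \eqref{e-up}, $L_n\le CL_n^0+o(1)I$. So $\E^K\le C\E$ by Lemma \ref{l-comp}. Conversely, split the kernel of $H^P_{r^\gamma}$ into dyadic shells. Using \eqref{e-dom}, and Proposition \ref{p-reg}(b) for $P$, we get
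\[
I-H^P_{r^\gamma}\lesssim\sum_{i\ge0}e^{-c2^i}\eta(2^ir)\,L_K\lesssim\eta(r)L_K,\qquad r\ge1.
\]
Take $r=s^{1/\gamma}r_n$ and use \eqref{e-Y}. This gives $Y_s(L_n^0)\le CL_n$ for large $n$, with $C$ independent of $s$. Hence $\E\le C\E^K$. Lemma \ref{l-tensor} gives the existence and uniqueness of $A_K$.
\end{proof}

From now on, balls in $\X$ are open. A \emph{local symmetry} of a scaling limit is a map $g:B(x,\rho)\to\X$ that is the limit of maps $g_n\in\G$ with domains $B(x_n,8\rho r_n)$, where $x_n\to x$. It is a measure preserving isometry of $U=B(x,\rho)$ onto $gU=B(gx,\rho)$.

\begin{lemma}\label{l-inv}
Let $K$ be admissible and local.
\begin{enumerate}[(a)]
\item Let $g\in\G$ have domain $B(x,R)$, and let $y\in B(x,R/4)$. The $K$-walks $X$ from $y$ and $X'$ from $gy$ can be coupled so that $X_t\in B(x,R/2)$ and $X'_t=gX_t$, except with probability at most $\pi_t(R/8)+2tT(R/(8\ell))$.
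\item Suppose that $K$ converges, and let $g:U\to gU$ be a local symmetry. Then $\E^K(f\circ g^{-1})=\E^K(f)$ for all $f\in C_c(U)$, the value $\infty$ being allowed.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) While $X$ is in $B(y,R/8)$, jumps of length at most $R/(8\ell)$ have the same rates for $X$ and for $g^{-1}X'$. Make these jumps together. The coupling fails only if $X$ exits or one of the walks makes a longer jump.

(b) Let $f'=f\circ g^{-1}$. By (a) and \eqref{e-exit},
\[
\ip{\mathbf P_tf}f-\ip{\mathbf P_tf'}{f'}=O\big(\exp(-c\rho/t^{1/\gamma})\big)=o(t)\qquad\text{as }t\downarrow0.
\]
Now use $\norm f_2=\norm{f'}_2$ and $\E^K(f)=\lim_{t\downarrow0}t^{-1}\ip{f-\mathbf P_tf}f$.
\end{proof}

Energy measures are determined by $\int\varphi\,d\nu_f=\E(f,\varphi f)-\frac12\E(f^2,\varphi)$. So a local symmetry preserves the energy measures of both $\E$ and $\E^K$. It therefore induces an orthogonal isomorphism
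\[
W_g:\mathbf 1_U\HH\to\mathbf 1_{gU}\HH,\qquad W_g(\varphi\,\partial f)=(\varphi\circ g^{-1})\,\partial(f\circ g^{-1}),
\]
where $f\in\F\cap C_c(U)$. Define
\begin{equation}\label{e-A}
\A=\{\text{tensors }A:\ AW_g=W_gA\text{ on }\mathbf 1_U\HH\text{ for every local symmetry }g\}.
\end{equation}
This is a norm closed unital $*$-algebra. By Lemma \ref{l-tensor}(b), it contains $A_K$ whenever $K$ is admissible, local, and converges along some subsequence.

\section{Upper bound on the dimension of \texorpdfstring{$\A$}{A}}

Assume \eqref{e-R} and take $o_n=o$. For $x$ in a countable dense subset of $\X$ and rational $\rho>0$, choose $x_n\to x$ and apply \eqref{e-R} to $B(x_n,8\rho r_n)$. By a diagonal argument, we may pass to a subsequence along which all the resulting maps converge. Then, for some $C_1$ depending only on $C_0$,
\begin{equation}\label{e-RX}
\begin{gathered}
\text{every ball $B(x,\rho)\subset\X$ lies in the domain of}\\
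\text{a local symmetry $g$ with $d(o,gx)\le C_1\rho$.}
\end{gathered}
\end{equation}

\begin{theorem}\label{t-dim}
If a scaling limit satisfies \eqref{e-RX}, then the self-adjoint elements of $\A$ form a space of dimension at most $N$. The number $N$ depends only on $C_1$ and on the constants in \eqref{e-vol} and \eqref{e-sg}.
\end{theorem}

We first recall some known estimates. Put $v(\rho)=m(B(o,\rho))$. The measure $m$ is doubling, and $m(B(x,\rho))\asymp v(\rho)$. By Poissonization, \eqref{e-sg} passes to the limit. So $\E$ has two-sided sub-Gaussian heat kernel estimates at all scales. These imply the Faber--Krahn and Poincar\'e inequalities, the capacity upper bound, and the mean value and H\"older estimates for harmonic functions \cite{GT,GHL2}. We use them in the following form. There are $\Lambda\ge8$, $\theta>0$ and $C$ such that for all $x\in\X$ and $\rho>0$:
\begin{enumerate}[(i)]
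\item $\norm w_2^2\le C\rho^\gamma\E(w)$ for all $w$ in the closure $\F_0(B(x,\rho))$ of $\F\cap C_c(B(x,\rho))$.
\item There is $\chi\in\F\cap C_c(B(x,2\rho))$, equal to $1$ on $B(x,\rho)$, with $\E(\chi)\le Cv(\rho)/\rho^\gamma$.
\item If $u\in\F$ is harmonic in $B(x,\Lambda\rho)$, then for $y,z\in B(x,8\rho)$,
\[
|u(y)-u(z)|^2\le C\Big(\frac{d(y,z)}\rho\Big)^\theta\frac{\rho^\gamma}{v(\rho)}\,\nu_u(B(x,\Lambda\rho)).
\]
\end{enumerate}
Here $u$ is harmonic in $U$ if $\E(u,w)=0$ for all $w\in\F_0(U)$. The constants do not depend on the scaling limit.

For each $\rho>0$, fix a maximal $\rho$-separated set $\{x_i\}$ in $\X$. Fix also a partition of unity $\{\varphi_i\}$ in which $\varphi_i$ is $C_2/\rho$-Lipschitz and supported in $B(x_i,2\rho)$. Let $\mathcal N_\rho$ be the set of those $x_i$ within distance $(3\Lambda C_1+1)\rho$ of $o$. Its cardinality is bounded independently of $\rho$.

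A \emph{test pair} at scale $\rho$ is a pair $(\varphi,u)$ such that, for some $z\in\mathcal N_\rho$,
\begin{itemize}
\item $\varphi:\X\to[0,1]$ is $C_2/\rho$-Lipschitz and supported in $B(z,4\rho)$;
\item $u\in\F$ is harmonic in $B(z,\Lambda\rho)$, and $\nu_u(B(z,\Lambda\rho))\le1$.
\end{itemize}
For a tensor $A$, let $|A|_\rho$ be the supremum of $|\ip{\varphi A\partial u}{\partial u}|$ over all test pairs. This is a seminorm, and $|A|_\rho\le\norm A$.

\begin{lemma}\label{l-detect}
There is $C_3$ such that $\norm A\le C_3\liminf_{\rho\downarrow0}|A|_\rho$ for every self-adjoint $A\in\A$.
\end{lemma}
\begin{proof}
Let $f$ be in the domain of the operator $\LL$ associated with $\E$. Put $B_i=B(x_i,3\Lambda\rho)$. Write $f=u_i+w_i$, with $u_i$ harmonic in $B_i$ and $w_i\in\F_0(B_i)$. Then $\E(w_i)=\ip{\LL f}{w_i}$, so (i) gives $\E(w_i)\lesssim\rho^\gamma\int_{B_i}(\LL f)^2\,dm$. Since the $B_i$ have bounded overlap,
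\[
\sum_i\E(w_i)\lesssim\rho^\gamma\norm{\LL f}_2^2,\qquad\sum_i\nu_{u_i}(B_i)\lesssim\E(f)+\rho^\gamma\norm{\LL f}_2^2.
\]
By the Cauchy--Schwarz inequality, as $\rho\downarrow0$,
\begin{equation}\label{e-loc}
\E_A(f)=\sum_i\ip{\varphi_iA\partial f}{\partial f}=\sum_i\ip{\varphi_iA\partial u_i}{\partial u_i}+o(1).
\end{equation}

Fix $i$, and let $g$ be given by \eqref{e-RX} for the ball $B_i$. There is $z\in\mathcal N_\rho$ with $d(z,gx_i)\le\rho$. By (iii), $u_i$ is continuous in $B_i$. So it agrees on $B(x_i,2\Lambda\rho)$ with some $\tilde u_i\in\F\cap C_c(B_i)$. The function $\tilde u_i\circ g^{-1}$ is harmonic in $B(z,\Lambda\rho)$, and its energy there is at most $\nu_{u_i}(B_i)$. After normalization, it forms a test pair with $\varphi_i\circ g^{-1}$. Since $A$ commutes with $W_g$,
\[
|\ip{\varphi_iA\partial u_i}{\partial u_i}|\le|A|_\rho\,\nu_{u_i}(B_i).
\]
Inserting this in \eqref{e-loc} gives $|\E_A(f)|\le C_3\,\E(f)\liminf_{\rho\downarrow0}|A|_\rho$. The domain of $\LL$ is dense in $\F$, so Lemma \ref{l-tensor}(a) completes the proof.
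\end{proof}

\begin{lemma}\label{l-net}
For each $\eps>0$ there is $N(\eps)$ with the following property. For every $\rho>0$ there are linear functionals $\lambda_1,\dots,\lambda_{N(\eps)}$ on the space of tensors such that
\[
|A|_\rho\le\eps\norm A+\max_j|\lambda_j(A)|.
\]
\end{lemma}
\begin{proof}
Fix $z\in\mathcal N_\rho$. For a test pair at $z$, put $\hat u=(v(\rho)/\rho^\gamma)^{1/2}(u-u(z))$. By (iii), the functions $\varphi$ and $\hat u$ are uniformly bounded and uniformly H\"older on $B(z,8\rho)$ in the metric $d/\rho$. This space is doubling, uniformly in $\rho$. So for $\delta>0$ the test pairs at $z$ fall into a number of classes bounded in terms of $\delta$, such that two pairs in one class satisfy $|\varphi-\varphi'|\le\delta$ and $|\hat u-\hat u'|\le\delta$ on $B(z,8\rho)$.

Let $\chi$ be the function of (ii) for $B(z,4\rho)$. The Caccioppoli inequality for the harmonic function $w=u-u'$ gives
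\[
\nu_w(B(z,4\rho))\le4\int(w-w(z))^2\,d\nu_\chi\lesssim\delta^2.
\]
Hence $|\ip{\varphi A\partial u}{\partial u}-\ip{\varphi'A\partial u'}{\partial u'}|\lesssim\delta\norm A$. Take $\delta$ small, and choose one pair from each class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-dim}]
Let $\eps=1/(2C_3)$ and $N=N(\eps)$. Suppose that $\mathcal W$ is a space of self-adjoint elements of $\A$ of dimension $N+1$. By Lemma \ref{l-net}, for each $\rho$ there is $A_\rho\in\mathcal W$ with $\norm{A_\rho}=1$ and $|A_\rho|_\rho\le\eps$. Along some sequence $\rho\downarrow0$, the $A_\rho$ converge in norm to an $A\in\mathcal W$. Then $\norm A=1$ and $\liminf_{\rho\downarrow0}|A|_\rho\le\eps$. This contradicts Lemma \ref{l-detect}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Pass to a subsequence that defines a scaling limit satisfying \eqref{e-RX}, and define $\A$ by \eqref{e-A}. We keep this algebra when passing to further subsequences. Part (c) follows from Proposition \ref{p-lim} and the observation after \eqref{e-A}.

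(a) By Theorem \ref{t-dim}, each self-adjoint element of $\A$ has finite spectrum, and its spectral projections lie in $\A$. So $I$ is a sum of at most $N$ orthogonal minimal projections $e_i$, and the self-adjoint elements of $e_i\A e_i$ are multiples of $e_i$. If $0\ne a\in e_i\A e_j$, then $aa^*$ and $a^*a$ are positive multiples of $e_i$ and $e_j$. Thus $e_j\A e_j$ is a real Banach division algebra, of dimension at most $4$ by the Gelfand--Mazur theorem. Moreover, left multiplication by $a^*$ embeds $e_i\A e_j$ in it. Hence $\dim\A\le D:=4N^2$.

Choose $l$ and $\xi\in\HH^l$ such that $a\mapsto a\xi$ is injective on $\A$. The action of $\A$ on $\A\xi$ is a faithful unital $*$-representation of dimension at most $D$.

(b) It remains to find one subsequence that serves all $K$. For given integers $R$ and $\ell$, consider the local operators of range at most $R$ with locality constant $\ell$. By \eqref{e-R}, their off-diagonal kernels are determined by finitely many entries near $o$. So those satisfying \eqref{e-M} have a countable subset that is dense in the supremum norm. Let $\mathcal D$ be the union of these subsets over $R$ and $\ell$. Pass to a subsequence along which every member of $\mathcal D$ converges.

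Let $K$ be local and satisfy \eqref{e-M}. By Lemma \ref{l-avg}, deleting its jumps longer than $2^i$ changes $\E_K$ by at most $C\sum_{j>i}2^{j\gamma}w_j\,\E_K$. So for each $\eps>0$ there is $K'\in\mathcal D$ with
\[
(1-\eps)\E_{K'}\le\E_K\le(1+\eps)\E_{K'}.
\]
By Lemma \ref{l-comp}, the same bounds hold between $\E^{K'}$ and any subsequential limit of $K$. Thus all subsequential limits of $K$ agree, and $K$ converges. Put $\Sigma(K)=A_K$.
\end{proof}

\section{From one scale to all scales}

The next proposition uses neither locality nor \eqref{e-R}.

\begin{proposition}\label{p-one}
Let $K$ and $K'$ satisfy \eqref{e-M}, and put $\delta(t)=\sup_x\|h^K_t(x,\cdot)-h^{K'}_t(x,\cdot)\|_1$. If $\liminf_{t\to\infty}\delta(t)=0$, then $\E^K=\E^{K'}$ on every scaling limit along which both converge.
\end{proposition}
\begin{proof}
Let $t=r^\gamma$ with $r\ge1$, and let $\rho\ge r$. Proposition \ref{p-reg}(b), with $\sqrt{r\rho}$ in place of $r$, gives $\pi_t(\rho)\lesssim(r/\rho)^{\gamma/2}$. To leave a ball of radius $8\rho$ without a jump longer than $\rho$, the walk must make four successive exits from balls of radius $\rho$. Therefore
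\[
\pi_t(8\rho)\le\pi_t(\rho)^4+tT_K(\rho)\lesssim(r/\rho)^{2\gamma}+tT_K(\rho).
\]
The same holds for $K'$. Put $\bar T=T_K+T_{K'}$.

Let $a\ge1$. Split the symmetric kernel $|h^K_t(x,y)-h^{K'}_t(x,y)|\mu(x)\mu(y)$ into the part with $d(x,y)\le8ar$ and the dyadic shells beyond it. By \eqref{e-dom} for $P$,
\begin{align*}
|\ip{(H^K_t-H^{K'}_t)f}f|
&\lesssim\Big[\delta(t)(ar)^\gamma+\sum_{i\ge0}(2^iar)^\gamma\big((2^ia)^{-2\gamma}+t\bar T(2^iar)\big)\Big]\E_P(f)\\
&\lesssim t\Big[\delta(t)a^\gamma+a^{-\gamma}+\int_{a/2}^\infty s^{\gamma-1}\bar T(s)\,ds\Big]\E_P(f).
\end{align*}
Given $\eps>0$, choose $a$ large and then $t$ with $\delta(t)$ small. Since $\E_P\lesssim\E_{K'}$, we can make the right side at most $\eps t\,\E_{K'}(f)$. For this $t$, \eqref{e-Y} gives
\[
Y_t(L_K)\le t^{-1}(I-H^K_t)\le t^{-1}(I-H^{K'}_t)+\eps L_{K'}\le(1+\eps)L_{K'}.
\]

Now let $r_n\to\infty$ be arbitrary and let $s>0$. As soon as $sr_n^\gamma\ge t$,
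\[
Y_s(r_n^\gamma L_K)\le r_n^\gamma Y_t(L_K)\le(1+\eps)r_n^\gamma L_{K'}.
\]
By Lemma \ref{l-comp}, $\E^K\le(1+\eps)\E^{K'}$. Let $\eps\downarrow0$, and exchange $K$ and $K'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-llt}]
(a)$\Rightarrow$(b). Let $r_n$ be the subsequence of Theorem \ref{t-main}, and let $x_n\in\Gamma$ be arbitrary. Fix $a\ge1$. By \eqref{e-R}, there are $g_n\in\G$ with domains $B(x_n,ar_n)$ and $d(o,g_nx_n)\le C_0ar_n$. The two walks have the same limit on $\X$. So by \eqref{e-exit}, the $\ell^1$ distance between their laws at time $r_n^\gamma$, started at $g_nx_n$, tends to $0$. By Lemma \ref{l-inv}(a) and \eqref{e-exit},
\[
\limsup_{n\to\infty}\big\|h^K_{r_n^\gamma}(x_n,\cdot)-h^{K'}_{r_n^\gamma}(x_n,\cdot)\big\|_1\lesssim e^{-ca}.
\]
Since $a$ and $x_n$ are arbitrary, $\delta(r_n^\gamma)\to0$.

(b)$\Rightarrow$(c) is Proposition \ref{p-one}.

(c)$\Rightarrow$(d). Suppose that $V(r_n)|h^K_{r_n^\gamma}-h^{K'}_{r_n^\gamma}|(x_n,y_n)\ge\eps$ for some $r_n\to\infty$. By equicontinuity, the same holds with $\eps/2$ on a ball about $y_n$ of radius comparable to $r_n$. So the $\ell^1$ distance between the laws started at $x_n$ stays bounded below. Pass to a scaling limit based at $x_n$ along which both walks converge. By (c) and \eqref{e-exit} this distance tends to $0$, a contradiction.

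(d)$\Rightarrow$(a). The limit densities on $\X$ agree, so the limit forms agree. Apply Lemma \ref{l-tensor}(a).
\end{proof}

\section{Feller's condition and the case of gaskets and carpets}\label{s-ex}

We first show that \eqref{e-F} is necessary on every graph satisfying \eqref{e-vol} and \eqref{e-sg}.

\begin{proposition}\label{p-nec}
Let $K$ satisfy \eqref{e-J}. Consider a scaling limit along radii $r_n$ with $M_\phi(r_n)\lesssim r_n^\gamma/\phi(r_n)$. Suppose that for some $t_n$ the processes $(X^K_{tt_n})_{t\ge0}$ converge in law, from all convergent sequences of starting points, to an $m$-symmetric diffusion. Then the Dirichlet form of that diffusion is zero.
\end{proposition}
\begin{proof}
Since the limit is continuous, the probability of a jump longer than $r_n$ by time $t_n$ tends to $0$. By \eqref{e-tail}, $t_nT(r_n)\to0$ and $t_n/\phi(r_n)\to0$. Hence $t_nM_\phi(r_n)=o(r_n^\gamma)$. By \eqref{e-up}, $t_nL_K\le o(1)\,r_n^\gamma L_P+o(1)I$. Lemma \ref{l-comp} shows that the limit form is at most $\lambda\E$ for every $\lambda>0$.
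\end{proof}

Let $F\subset[0,1]^d$ be a generalized Sierpi\'nski carpet in the sense of \cite{BBKT}, with length scale factor $b$. Put $\widehat F=\bigcup_nb^nF$. Its graph is $\Gamma=\{z\in\Z^d:z+F\subset\widehat F\}$ with nearest neighbor edges. For the gasket $F$ we have $b=2$, and $\Gamma$ consists of the vertices and sides of the unit triangles of $\widehat F$. In both cases edges have weight one, and we add loops to make $\mu(x)$ constant.

The graph distance is comparable to the Euclidean distance. The estimates \eqref{e-vol} and \eqref{e-sg} hold, with $\gamma$ the walk dimension of Brownian motion on $F$; see \cite{Jon,BB1}, and \cite{BB2} for stability. To check \eqref{e-R}, note that a ball of radius $R\asymp b^n$, together with its neighbors, lies in a bounded number of cells of side $b^n$. Up to translation there are finitely many configurations of such cells, the same for each $n$. Each of them occurs within distance $Cb^n$ of the origin.

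Let $\E^B$ be the Dirichlet form of Brownian motion on $\widehat F$. It is the sum over unit cells of copies of the Brownian form $\E^F$ on $F$, and it has sub-Gaussian heat kernel estimates \cite{BP}, \cite[Proposition 2.6]{CC2}. Its energy measures do not charge the boundaries of cells. For the gasket these boundaries are finite sets. For carpets this is \cite[Corollary 4.9]{CC1}. We write $S^\circ$ for a cell $S$ without its three corners, or without the faces of its cube.

Along any subsequence of $r_n=b^n$, a scaling limit is $\widehat F$ with a metric comparable to the Euclidean one. We normalize $V$ so that $m$ is the Hausdorff measure.

\begin{lemma}\label{l-scalar}
Let $K$ be admissible and local, and suppose that it converges along a subsequence of $b^n$. Then $\E^K$ is a positive multiple of $\E^B$.
\end{lemma}
\begin{proof}
The forms $\E$ and $\E^B$ have sub-Gaussian estimates with the same exponents. So they have the same domain and are comparable \cite[Theorem 4.2]{GHL1}. By Proposition \ref{p-lim} and Lemma \ref{l-tensor}, the energy measures $\nu^K$ of $\E^K$ are comparable to those of $\E^B$. In particular they do not charge cell boundaries.

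Let $g$ map a cell $S$ onto a cell $S'$ of the same size, by a translation for the gasket or by a cube isometry for carpets. Near each point of $S^\circ$, the map $g$ is a local symmetry. By Lemma \ref{l-inv},
\begin{equation}\label{e-cell}
\nu^K_{f\circ g}(S^\circ)=\nu^K_f(S'^\circ).
\end{equation}

\emph{Carpets.} On the domain of $\E^F$ define $\E'(f)=\nu^K_f(F^\circ)$. Then $\E'\asymp\E^F$, so $\E'$ is a nonzero, regular, strongly local and conservative Dirichlet form on $F$. Let $S$ be a cell of level $n$, let $l_n$ be the number of such cells, and let $\Phi_S:F\to S$ be the folding map. By \eqref{e-cell}, $\E'(f\circ\Phi_S)=l_n\nu^K_f(S^\circ)$. Hence the cell energies $l_n^{-1}\E'(f\circ\Phi_S)$ are invariant under isometries between cells, and they sum to $\E'(f)$. The domain is that of $\E^F$, so it is preserved by these operations. Thus $\E'$ is locally symmetric in the sense of \cite[Definition 2.15]{BBKT}.

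By \cite[Theorem 1.2]{BBKT}, such a form is unique up to a scalar. So $\E'$ is a multiple of $\E^F$. Now sum over unit cells, using \eqref{e-cell}.

\emph{Gasket.} Let $u$ be harmonic for $\E^B$ in a cell $S$ of side $2^{-j}$, with corner values $a\in\R^3/\R(1,1,1)\cong\R^2$. By \eqref{e-cell},
\[
\nu^K_u(S^\circ)=(5/3)^j\ip{G_ja}a
\]
for a symmetric matrix $G_j$ that does not depend on $S$. By comparability with $\E^B$, the $G_j$ are bounded.

Restriction of harmonic functions to the three subcells is given by symmetric matrices $R_1,R_2,R_3$. They have eigenvalues $3/5$ and $1/5$, and are conjugate by rotations through $2\pi/3$ \cite{Kig}. Additivity gives
\[
G_j=\frac53\sum_{i=1}^3R_iG_{j+1}R_i.
\]
A direct computation shows that this map fixes the identity and multiplies traceless symmetric matrices by $4/5$. Since the $G_j$ are bounded as $j\to\infty$, they all equal one scalar matrix. So $\E^K$ is a fixed multiple of $\E^B$ on compactly supported piecewise harmonic functions, and these are dense.
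\end{proof}

\begin{proof}[Proof of Theorem \ref{t-carpet}]
(a) By Proposition \ref{p-lim} and Lemma \ref{l-scalar}, every subsequence of $b^n$ has a further subsequence along which $K$ converges to Brownian motion at some constant positive speed. The Brownian density $\mathbf p^B_t(0,0)$ is continuous and decreases strictly from $\infty$ to $0$. Define $\sigma_n$ by
\[
V(b^n)\,h^K_{\eta(b^n)}(0,0)=\mathbf p^B_{\sigma_n}(0,0).
\]
Along each such subsequence, $\sigma_n$ tends to the speed. So $\sigma_n\asymp1$, and $t_n=\eta(b^n)/\sigma_n$ has the required properties.

(b) Apply Theorem \ref{t-main} to $r_n=b^n$. By Lemma \ref{l-scalar}, $\Sigma(K)=\sigma I$ for some $\sigma>0$. For small $a>0$, the operators $I-aL_K$ and $I-a\sigma L_P$ are Markov and local, and satisfy \eqref{e-M}. Both have covariance $a\sigma I$. Apply Theorem \ref{t-llt}(d).

(c) Sufficiency follows from (a). If \eqref{e-F} fails, then by monotonicity of $\phi$ and $M_\phi$ it fails along a sequence of powers of $b$. Apply Proposition \ref{p-nec}.
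\end{proof}

\begin{example}
The covariance need not be a scalar when $\gamma>2$. Put $\Gamma_0=\{0\}\subset\Z^2$ and $\Gamma_{n+1}=\Gamma_n+3^n\{0,\pm e_1,\pm e_2\}$. The union $\Gamma$ is the Vicsek tree, with $\gamma=\log15/\log3$. Add loops as above, let $\G$ consist of translations, and take $r_n=3^n$. By the series law, $\E(f)$ is a multiple of $\int|f'|^2$ with respect to length on the skeleton of the unbounded Vicsek set. So $\HH$ is the $L^2$ space of the skeleton, and tensors are bounded functions on it.

An element of $\A$ has the same restriction, up to translation, to the horizontal axes of all cells of a given size. On each such axis it therefore has arbitrarily small periods, so it is constant. The same holds for vertical axes. Thus $\Sigma(K)$ is a pair $(\sigma_1,\sigma_2)$. Multiplying the horizontal and vertical rates of $P$ by $\sigma_1$ and $\sigma_2$ gives a walk with the same covariance. By Theorem \ref{t-llt}, applied after slowing both walks by a common factor, every local walk satisfying \eqref{e-M} is asymptotic to exactly one of these nearest neighbor walks.
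\end{example}

\end{document}
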